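\documentclass[11pt,reqno]{amsart}
\usepackage{amsthm,amsfonts,amssymb}
\usepackage[margin=1.1in]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\ZZ}{\mathcal{Z}}
\newcommand{\pr}{\partial}
\newcommand{\ol}{\overline}
\newcommand{\Om}{\Omega}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\tr}{tr}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[The extension problem for large data]{The extension problem for the constraint equations with large data}
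\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $(\bar g,\bar k)$ be a solution of arbitrary size to the vacuum constraint equations on the unit ball of $\R^3$. We prove that it extends to an asymptotically flat vacuum solution on $\R^3$ if and only if it has an asymptotically flat extension satisfying the dominant energy condition. The vacuum extension is as regular as $(\bar g,\bar k)$, is Schwarzschild outside a compact set, and is maximal if the given extension is. In particular, every smooth maximal solution with untrapped boundary extends, as does every maximal solution that is small in a scale-invariant norm. On the other hand, there are smooth solutions, arbitrarily close to the flat one in $H^{3/2}\times H^{1/2}$, that have no extension. The proof replaces matter by high-frequency gravitational waves.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

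\subsection{The Cauchy problem and the constraint equations}
Initial data for the Einstein equations consist of a Riemannian metric $g$ and a symmetric $2$-tensor $k$ on a $3$-manifold. Their energy and momentum densities are
\[
\mu=\tfrac12\big(R(g)+(\tr_gk)^2-|k|_g^2\big),\qquad J=\Div_gk-d(\tr_gk).
\]
The data are \emph{vacuum} if they solve the constraint equations $\mu=0$, $J=0$. They satisfy the \emph{dominant energy condition} if $\mu\ge|J|_g$. They are \emph{maximal} if $\tr_gk=0$, and \emph{time-symmetric} if $k=0$. We write $e$ for the Euclidean metric, $r=|x|$, and $B_R=\{r<R\}\subset\R^3$. \emph{Schwarzschild data} always means $\big((1+\frac m{2r})^4e,0\big)$ with $m\ge0$.

\subsection{The extension problem and the main theorem}
We study the following question, which Czimek \cite{Cz} considered in order to localise the bounded $L^2$ curvature theorem.

\medskip
\noindent{\bf Extension problem.} \emph{Which vacuum data on $B_1$ are restrictions of asymptotically flat vacuum data on $\R^3$ with the same regularity? Can maximality be preserved?}
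\medskip

Earlier results are of three kinds.
\begin{itemize}
\item \emph{Small data.} Czimek \cite{Cz} extended maximal data that are close to $(e,0)$ in $H^2\times H^1$, and expected the threshold to be $s>3/2$ derivatives of the metric. The obstruction-free gluing of Czimek--Rodnianski \cite{CR} and Mao--Oh--Tao \cite{MOT} joins almost flat data to a prescribed exterior. In \cite{MOT} this is done for $s>3/2$, without control of $\tr_gk$. Sharp extension results with a mean curvature condition are announced in \cite{IMOT}.
\item \emph{Large data.} Chru\'sciel--Delay \cite{CD} treat perturbations of a given solution, and Chru\'sciel--Cong \cite{CC} extend smooth data a short distance beyond the boundary. Asymptotically flat exteriors that match Bartnik's boundary data are constructed under geometric hypotheses in, for example, \cite{MX,MW}.
\item \emph{Flexibility of scalar curvature.} After work of Lohkamp \cite{Lo}, Wan \cite{Wa} and Chen--Ma \cite{CM} proved that metrics with $R\ge0$ are $C^0$-limits of scalar-flat metrics. Touati--Wan \cite{TW} showed that scalar curvature can be lowered exactly by a localised deformation. These results concern smooth data with $k=0$. For $k\ne0$, Touati \cite{To} approximated small null dust data by vacuum data, using a deformation that is not localised.
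\end{itemize}

We give a necessary and sufficient condition for data of any size. The precise statements are in Section \ref{sec:statements}.

\begin{theorem}[Main theorem, rough version]\label{thm:rough}
Vacuum data on $B_1$ have an asymptotically flat vacuum extension of the same regularity if and only if they have an asymptotically flat extension, possibly with corners, that satisfies the dominant energy condition. The same equivalence holds within the class of maximal data.
\end{theorem}

\noindent\textit{Comments on the result.}
\begin{enumerate}
\item The second condition is an inequality and can often be checked by hand. Let $H$ be the mean curvature of $\Sigma=\pr B_1$. We deduce that \emph{all} smooth maximal vacuum data with $H>|\tr_\Sigma\bar k|$ have a maximal vacuum extension. If maximality is not required, it suffices that one of the null expansions $H\pm\tr_\Sigma\bar k$ is positive. See Theorem \ref{thm:large}.
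\item Smallness of the scale-invariant quantity $\|\bar g-e\|_{L^\infty}+\|\pr\bar g\|_{L^3}+\|\bar k\|_{L^3}$ also suffices. In the range $s>3/2$ we moreover obtain the estimates of \cite{Cz}, with an exterior that is exactly Schwarzschild. See Theorem \ref{thm:small}. The part with estimates is close in spirit to \cite{MOT}.
\item Not all data extend. Theorem \ref{thm:no} gives smooth counterexamples that are arbitrarily small in $H^{3/2}$. Thus the threshold $s>3/2$ is sharp, and the $L^\infty$ term above cannot be dropped.
\item The main step is Theorem \ref{thm:subtract}: matter that satisfies the dominant energy condition, strictly on some ball, can be removed exactly by a localised deformation. For smooth time-symmetric data the closest result is \cite[Theorem 1.1]{TW}. Here the matter may carry momentum, be a measure, and degenerate arbitrarily at the boundary of the domain.
\item For large data we make no claim about the mass of the extension or about the absence of horizons.
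\end{enumerate}

\subsection{Strategy of the proof of the main theorem}
We work with $(g,k)\in W^{1,p}\times L^p$, $p>3$, and measure $(\mu,J)$ in $W^{-1,p}$. High-frequency waves of finite energy are bounded in the first norm, and the oscillating errors they create are small in the second. There are three steps.
\begin{itemize}
\item {\bf Step A.} A small change of $(\mu,J)$ can be realised by a localised deformation, up to a finite-dimensional error supported in a prescribed ball. The constants are uniform on bounded sets of data. This uses support-preserving operators of Bogovski\u\i{} type, as in \cite{MOT,IMOT}.
\item {\bf Step B.} The averaged densities of plane waves fill the cone $-\mu\ge|J|$, so waves can cancel any dominant matter up to a small error. This backreaction mechanism goes back to Choquet-Bruhat \cite{CB} and Burnett \cite{Bu}, and also underlies \cite{To,Wa,CM,TW}.
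\item {\bf Step C.} We vary the amount of matter cancelled in the ball of Step A, and remove the finite-dimensional error by Brouwer's theorem. Related uses of parameters appear in \cite{CS,Wa,CM}.
\end{itemize}

Section \ref{sec:source} contains Step A, and Section \ref{sec:waves} contains Steps B and C. The main theorem is proved in Section \ref{sec:main}, and its consequences in Sections \ref{sec:large}--\ref{sec:no}. Higher regularity is treated in Appendix \ref{app}.

\section{Preliminaries}

\subsection{Basic notation and function spaces}
Fix $p\in(3,\infty)$ and put $\alpha=1-3/p$. By \emph{data} we mean a Riemannian metric $g\in W^{1,p}_{loc}\subset C^\alpha_{loc}$ and a symmetric tensor $k\in L^p_{loc}$. For $s\in[1,\infty]$, the data are \emph{of class $H^s$} if in addition $(g,k)\in H^s_{loc}\times H^{s-1}_{loc}$, where $s=\infty$ means smooth. On $B_1$ all these conditions are required up to the boundary. If $s>3/2$, then $H^s\times H^{s-1}\subset W^{1,p}\times L^p$ for some $p>3$. A \emph{domain} is a bounded connected open set with smooth boundary. To extend functions we use Stein's operator \cite{St}, which is bounded on all the Sobolev and Lebesgue spaces used here.

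Let $\theta=g^{1/2}$ be the positive square root of the matrix $g$. We write
\[
k=\theta\kappa\theta+\tfrac13\tau g,\qquad \kappa\text{ symmetric and trace-free},\quad\tau=\tr_gk,
\]
and identify the data with $u=(g,\kappa,\tau)$. Put $Du=(\pr g,\kappa,\tau)$ and $u_e=(e,0,0)$. By the product estimates in Appendix \ref{app}, regularity can be measured equally well in $k$ or in $(\kappa,\tau)$. On $\R^3$ we use the spaces
\begin{align*}
\X&=W^{1,p}\times L^p\times L^p,&\X^s&=\X\cap(H^s\times H^{s-1}\times H^{s-1}),\\
\Y&=W^{-1,p}(\R^3;\R^4),&\Y^s&=\Y\cap H^{s-2}.
\end{align*}
For a compact set $K$, let $\Y_K$ consist of the elements of $\Y$ supported in $K$. Let $\X_K$ consist of the triples $v=(h,w,0)\in\X$ supported in $K$, with $h,w$ symmetric and $w$ trace-free. Adding such a triple to $u$ does not change $\tr_gk$. Finally, let
\[
\U_M=\{u:\ \|u-u_e\|_\X\le M,\ M^{-1}e\le g\le Me\}.
\]
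Deformations supported in $K$ depend only on the data near $K$. When we use norms on $\R^3$, we therefore tacitly cut off $u-u_e$ outside a neighbourhood of $K$.

\subsection{The constraint map}
Let $\Phi(u)=(\mu,\theta^{-1}J)\in\R\times\R^3$. The coordinate formulas for $\mu$ and $J$ give
\begin{equation}\label{eq:Phi}
\Phi(u)=\pr_i\big(A^i(g)Du\big)+Q(g)(Du,Du),
\end{equation}
where $A^i(g)$ is linear, $Q(g)$ is symmetric bilinear, and both depend smoothly on the matrix $g$. Since $p>3$, the space $L^{p/2}$ embeds into $W^{-1,p}$, compactly for functions with support in a fixed ball. Hence \eqref{eq:Phi} defines a smooth map from an open subset of $u_e+\X$ to $\Y$. It sends data of class $H^s$ into $H^{s-2}_{loc}$, by Lemma \ref{lem:para}.

For a constant metric $g_0$, put
\[
L_{g_0}v=\pr_i\big(A^i(g_0)Dv\big),\qquad \RR_{g_0}(u)=\Phi(u)-L_{g_0}u,\qquad L=L_e.
\]
The map $\RR_{g_0}$ vanishes to second order at $(g_0,0,0)$. In the coordinates $y=\theta_0x$, where $\theta_0=g_0^{1/2}$,
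\begin{equation}\label{eq:L}
L_{g_0}(h,w,0)=\Big(\tfrac12\pr_a\pr_b\big(\tilde h_{ab}-\delta_{ab}\tr\tilde h\big),\ \pr_aw_{ab}\Big),\qquad\tilde h=\theta_0^{-1}h\theta_0^{-1}.
\end{equation}
The rescaled data $u^\rho(x)=(g,\rho\kappa,\rho\tau)(\rho x)$ satisfy
\begin{equation}\label{eq:scale}
\Phi(u^\rho)(x)=\rho^2\Phi(u)(\rho x),\qquad\|Du^\rho\|_{L^p}=\rho^\alpha\|Du\|_{L^p}.
\end{equation}

\begin{definition}
Let $\CC=\{(F^0,F')\in\R\times\R^3:F^0\ge|F'|\}$. A distribution $F$ is \emph{dominant} if $\langle F,\chi\rangle\in\CC$ for all test functions $\chi\ge0$. It is \emph{strictly dominant on a ball $V$} if $F-(c,0)$ is dominant on $V$ for some $c>0$. Data $u$ satisfy the \emph{dominant energy condition} if $\Phi(u)$ is dominant.
\end{definition}

\begin{definition}
Data $u$ on $\R^3$ are \emph{asymptotically flat} if $u^R\to u_e$ in $W^{1,p}\times L^p\times L^p$ on compact subsets of $\R^3\setminus\{0\}$ as $R\to\infty$.
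\end{definition}

For $p\le6$ this is weaker than the $H^2_{-1/2}\times H^1_{-3/2}$ condition of \cite{Cz}.

\subsection{Data with corners}
For a surface $\Sigma$ with unit normal $\nu$, let $H=\Div_\Sigma\nu$, $P=\tr_\Sigma k$ and $\omega=k(\nu,\cdot)|_{T\Sigma}$. The next lemma is standard, compare \cite{Mi,JW}.

\begin{lemma}\label{lem:corner}
Glue two smooth data sets that satisfy the dominant energy condition along an isometric boundary component, using Gaussian collars. Let $\nu$ point from the side $-$ to the side $+$. The resulting Lipschitz metric and bounded tensor satisfy the dominant energy condition if
\begin{equation}\label{eq:jump}
H_--H_+\ge\sqrt{(P_--P_+)^2+|\omega_--\omega_+|^2}.
\end{equation}
\end{lemma}

\begin{proof}
Write $g=dt^2+\gamma_t$. Up to bounded terms, $\mu=-\pr_tH$, $J(\nu)=-\pr_tP$ and $J|_{T\Sigma}=\pr_t\omega$. So \eqref{eq:jump} says that the singular part of the measure $(\mu,J)$ is dominant.
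\end{proof}

\subsection{A shell of matter}\label{sec:shell}
Let $\phi$ be a smooth radial function that equals a constant $\phi_0$ for $r\le\frac54$, equals $\frac1{2r}$ for $r\ge\frac74$, and has $\triangle\phi<0$ in between. For small $m\ge0$, choose diffeomorphisms $\Psi_m$, smooth in $m$ and with $\Psi_0=\mathrm{id}$, that equal $(1+m\phi_0)^{-2}x$ on $B_{9/8}$ and the identity outside $B_{5/4}$. The data
\[
u^{(m)}=\big(\Psi_m^*((1+m\phi)^4e),0,0\big)
\]
equal $u_e$ on $B_{9/8}$ and are Schwarzschild of mass $m$ outside $B_{7/4}$. Moreover,
\begin{equation}\label{eq:shell}
\Phi(u^{(m)})=m(1+m\phi)^{-5}F_*,\qquad F_*:=(-4\triangle\phi,0).
\end{equation}
We fix a ball $V_*$ whose closure lies in $\{\frac54<r<\frac74\}$, so that $F_*$ is strictly dominant on $V_*$.

\section{Precise statement of the results}\label{sec:statements}

\begin{theorem}[Main theorem, precise version]\label{thm:main}
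Let $s\in[1,\infty]$ and let $(\bar g,\bar k)$ be vacuum data of class $H^s$ on $B_1$. The following are equivalent.
\begin{enumerate}
\item[(a)] $(\bar g,\bar k)$ extends to asymptotically flat data on $\R^3$, merely in $W^{1,p}_{loc}\times L^p_{loc}$, that satisfy the dominant energy condition.
\item[(b)] $(\bar g,\bar k)$ extends to vacuum data of class $H^s$ on $\R^3$ that are Schwarzschild outside a ball.
\end{enumerate}
The equivalence also holds if both extensions are required to be maximal, or both time-symmetric.
\end{theorem}

\begin{theorem}[Large data]\label{thm:large}
Let $(\bar g,\bar k)$ be smooth vacuum data on $\ol{B_1}$. Define $H$ and $P$ on $\pr B_1$ using the outward normal.
\begin{enumerate}
\item If the data are maximal and $H>|P|$, then they have a smooth maximal vacuum extension to $\R^3$.
\item If $H+P>0$ everywhere, or $H-P>0$ everywhere, then they have a smooth vacuum extension to $\R^3$.
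\end{enumerate}
In both cases the extension is Schwarzschild outside a ball.
\end{theorem}

\begin{theorem}[Small data]\label{thm:small}
There is $\eps_0=\eps_0(p)>0$ such that the following holds for maximal vacuum data $(\bar g,\bar k)$ on $B_1$.
\begin{enumerate}
\item \underline{Scale-invariant smallness.} If the data are of class $H^s$, $s\in[1,\infty]$, and
\[
\|\bar g-e\|_{L^\infty(B_1)}+\|\pr\bar g\|_{L^3(B_1)}+\|\bar k\|_{L^3(B_1)}<\eps_0,
\]
then they have a maximal vacuum extension of class $H^s$ that is Schwarzschild outside $B_2$.
\item \underline{Estimates.} If $d:=\|(\bar g-e,\bar k)\|_{W^{1,p}\times L^p(B_1)}<\eps_0$, then there is a maximal vacuum extension $(g,k)$ that is Schwarzschild of mass $m\le Cd^2$ outside $B_2$. For all $s\in[1,\infty)$,
\[
\|(g-e,k)\|_{H^s\times H^{s-1}(B_3)}\le C_s\big(d+\|(\bar g-e,\bar k)\|_{H^s\times H^{s-1}(B_1)}\big).
\]
\end{enumerate}
\end{theorem}

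Part (2) with $p=6$ and integers $s\ge2$ contains the main theorem of \cite{Cz}, since all weighted norms used there are $O(m)$ on the Schwarzschild exterior.

\begin{theorem}[Data without extension]\label{thm:no}
For every $\eps>0$ there is a smooth scalar-flat metric $\bar g$ on $\ol{B_1}$ with $\|\bar g-e\|_{H^{3/2}(B_1)}<\eps$ such that $(\bar g,0)$ has no asymptotically flat extension satisfying the dominant energy condition.
\end{theorem}

\section{The constraint equations with a small source}\label{sec:source}

The aim of this section is the following result. The background $u$ need not be small or solve any equation.

\begin{proposition}\label{prop:corr}
Let $\Om$ be a domain, $V\subset\Om$ a ball and $M\ge1$. There are $\delta,C>0$ and a finite-dimensional space $\E\subset C_c^\infty(V;\R^4)$ with the following properties.
\begin{enumerate}
\item \underline{Existence.} For $u\in\U_M$ and $F\in\Y_{\ol\Om}$ with $\|F\|_\Y\le\delta$, there are $v\in\X_{\ol\Om}$ and $\psi\in\E$, depending continuously on $(u,F)$, such that
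\begin{equation}\label{eq:corr}
\Phi(u+v)=\Phi(u)+F+\psi,\qquad\|v\|_\X+\|\psi\|_{L^\infty}\le C\|F\|_\Y.
\end{equation}
\item \underline{Higher regularity.} For $s\in[1,\infty)$ we have $\|v\|_{\X^s}\le C_s(\|F\|_{\Y^s}+\|u-u_e\|_{\X^s})$.
\item \underline{Time symmetry.} If $k=0$ and $F=(F^0,0)$, then $v=(h,0,0)$ and $\psi=(\psi^0,0)$.
\end{enumerate}
\end{proposition}

\subsection{Surjectivity at a constant metric}
A \emph{cell} is a compact set $K\subset\ol{B_{10}}$ that is star-shaped with respect to every point of $B_1$. Fix $\eta\in C_c^\infty(B_1)$ with $\int\eta=1$. Let $\E_0$ consist of the $\R^4$-valued functions whose components are linear combinations of the $\pr^\beta\eta$, $|\beta|\le2$. Let $\PP$ be the space of $\R^4$-valued polynomials of degree at most $2$. Integration by parts shows that the $L^2$ pairing of $\E_0$ with $\PP$ is nondegenerate.

\begin{lemma}\label{lem:S}
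For each constant metric $g_0$ there is a pseudodifferential operator $S:f\mapsto(h,w,0)$, depending smoothly on $g_0$, of order $-2$ in $h$ and $-1$ in $w$, with the following properties. If $f$ is supported in a cell $K$, then so is $Sf$, and
\[
L_{g_0}Sf=f-\Pi f,\qquad \Pi f\in\E_0.
\]
The operator $\Pi$ is bounded, and $\Pi f=0$ if $f\perp\PP$. If $f=(f^0,0)$, then $w=0$.
\end{lemma}

\begin{proof}
The Bogovski\u\i{} operators $\mathcal B_i$ associated with $\eta$ satisfy $\pr_i\mathcal B_if=f-\eta\int f$ and preserve support in a cell. By Costabel--McIntosh \cite{CMc}, they are pseudodifferential operators with symbols locally in $S^{-1}_{1,0}$. We multiply them on both sides by a cut-off equal to $1$ near $\ol{B_{10}}$. Iterating the identity gives
\[
f^0=\pr_i\pr_j(\mathcal B_j\mathcal B_if^0)+(\Pi f)^0,\qquad f^b=\pr_i\pr_j\pr_l(\mathcal B_l\mathcal B_j\mathcal B_if^b)+(\Pi f)^b\quad(b=1,2,3).
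\]
Here $(\Pi f)^0$ is a combination of the $\pr^\beta\eta$ with $|\beta|\le1$, and $(\Pi f)^b$ of those with $|\beta|\le2$. They have the same moments as $f^0$ and $f^b$ up to order $1$ and $2$, respectively. So they vanish if $f\perp\PP$.

It remains to write these derivatives in the form \eqref{eq:L}, and we may work in the coordinates $y$. For the first component, it suffices that $\tilde h\mapsto\tilde h-(\tr\tilde h)e$ is invertible. For the others we use a classical identity for the conformal Killing operator $\mathcal KX=\sigma-\varphi e$, where $\sigma_{ab}=\frac12(\pr_aX_b+\pr_bX_a)$ and $\varphi=\frac13\Div X$. The linearised Ricci tensor of $\sigma$ vanishes, and that of $\varphi e$ is $-\frac12(\pr^2\varphi+\triangle\varphi\,e)$. Thus $\pr^2\varphi$ is a linear combination of second derivatives of $\mathcal KX$. Since $\pr_a\pr_bX_c=\pr_a\sigma_{bc}+\pr_b\sigma_{ac}-\pr_c\sigma_{ab}$, so is every third derivative of $X$. Taking adjoints, every vector field $\pr_i\pr_j\pr_lG^{ijl}$ is the divergence of a trace-free symmetric tensor formed linearly from the second derivatives of $G$. This defines $S$.
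\end{proof}

\subsection{The nonlinear problem on a cell}
\begin{lemma}\label{lem:cell}
For every $M$ there are $\delta_0,C>0$ such that the following holds. Let $K$ be a cell, and assume
\[
M^{-1}e\le g\le Me,\qquad\|Du\|_{L^p(B_{20})}\le\delta_0,\qquad F\in\Y_K,\qquad\|F\|_\Y\le\delta_0.
\]
Then \eqref{eq:corr} has a solution $v\in\X_K$, $\psi\in\E_0$ that is continuous in $(u,F)$ and satisfies part (3) of Proposition \ref{prop:corr}. Moreover, for $s\in[1,\infty)$,
\begin{equation}\label{eq:cellreg}
\|v\|_{\X^s}\le C_s\big(\|F\|_{\Y^s}+\|Du\|_{L^p(B_{20})}+\|Du\|_{H^{s-1}(B_{20})}\big).
\end{equation}
\end{lemma}

\begin{proof}
Let $g_0=g(0)$, $u_0=(g_0,0,0)$ and $\RR=\RR_{g_0}$. Cut off $u-u_0$ between $B_{15}$ and $B_{20}$. By Morrey's inequality we then have $\|u-u_0\|_\X\lesssim\delta_0$. Consider the equation
\begin{equation}\label{eq:fix}
f=F-\big(\RR(u+Sf)-\RR(u)\big),\qquad f\in\Y_K.
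\end{equation}
The term in brackets is supported in $K$ and vanishes at $f=0$. Since $\RR$ vanishes to second order at $u_0$, its Lipschitz constant on $\{\|f\|_\Y\le2\delta_0\}$ is $O(\delta_0)$. For small $\delta_0$, the contraction principle gives a solution with $\|f\|_\Y\le2\|F\|_\Y$, continuous in $(u,F)$. Then $v=Sf$ and $\psi=-\Pi f$ satisfy \eqref{eq:corr}. If $k=0$ and $F=(F^0,0)$, the iteration preserves the subspace $\{f=(f^0,0)\}$. The estimate \eqref{eq:cellreg} is proved in Appendix \ref{app}.
\end{proof}

\subsection{Reduction to cells}\label{sec:chain}
\begin{proof}[Proof of Proposition \ref{prop:corr}]
Let $\delta_0$ be the constant of Lemma \ref{lem:cell} for $2M$, and let $\Om_\rho=\{x:\mathrm{dist}(x,\R^3\setminus\Om)>2\rho\}$. Fix $\rho>0$ so small that
\begin{itemize}
\item $\rho^\alpha\|Du\|_{L^p}\le\delta_0$ for all $u\in\U_{2M}$;
\item $\Om_\rho$ is connected and contains a point $x_*$ with $B_\rho(x_*)\subset V$;
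\item the balls $B_{3\rho}(x)$, $x\in\Om_\rho$, cover $\ol\Om$;
\item for $x\in\Om_\rho$, the set $K(x)=\ol\Om\cap\ol{B_{10\rho}(x)}$ is star-shaped with respect to every point of $B_\rho(x)$.
\end{itemize}
The last property holds because, at scale $\rho$, the boundary is a graph with Lipschitz constant $O(\rho)$. By \eqref{eq:scale}, Lemma \ref{lem:cell} applies on each $K(x)$ to all $u\in\U_{2M}$, and leaves an error supported in $B_\rho(x)$. Let $\E$ be the rescaled copy of $\E_0$ on $B_\rho(x_*)$.

Write $F=\sum_n\chi_nF$, using a finite partition of unity with $\chi_n$ supported in $B_{3\rho}(x_n)$, $x_n\in\Om_\rho$. For each $n$, choose points $x_n=z_0,z_1,\dots,z_l=x_*$ in $\Om_\rho$ with $|z_i-z_{i+1}|\le\rho$. Apply the lemma on $K(z_0)$ with source $\chi_nF$. The error $\psi_0$ is supported in $B_\rho(z_0)\subset K(z_1)$. Apply the lemma on $K(z_1)$ to the new data with source $-\psi_0$, and continue in this way. The last error lies in $\E$. Treat the indices $n$ one after another.

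The total number of steps does not depend on $(u,F)$. So, for small $\delta$, all intermediate data lie in $\U_{2M}$ and all sources are small enough. Each assertion now follows from the corresponding one in Lemma \ref{lem:cell}.
\end{proof}

\section{Replacing matter by gravitational waves}\label{sec:waves}

\begin{theorem}[Removal of matter]\label{thm:subtract}
Let $u$ be data on $\R^3$, $\Om$ a domain and $s\in[1,\infty]$. Let $F\in\Y_{\ol\Om}$ be dominant, and strictly dominant on some ball in $\Om$. Assume that $\Phi(u)-F\in H^{s-2}_{loc}$, and that $u$ agrees outside $\ol\Om$ with a triple of class $H^s$. Then for every $\eps>0$ there are data $u'$ of class $H^s$ such that
\[
\Phi(u')=\Phi(u)-F,\qquad u'=u\ \text{ outside }\ol\Om,\qquad\|g'-g\|_{L^\infty}\le\eps.
\]
If $u$ is maximal, so is $u'$. If $u$ is time-symmetric and $F=(F^0,0)$, then $u'$ is time-symmetric.
\end{theorem}

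\subsection{Construction of the waves}
\begin{lemma}\label{lem:waves}
Let $u\in\U_M$ and $F\in L^\infty(\Om;\CC)$, and assume that $F-(6c,0)\in\CC$ on a ball $V\subset\Om$, with $c>0$. Let $\E\subset C_c^\infty(V;\R^4)$ be finite-dimensional, and put $\T=\{t\in\E:\|t\|_{L^\infty}\le c\}$. For every $\eps>0$ there is a continuous map $t\mapsto W_t=(h_t,w_t,0)$ from $\T$ to a finite-dimensional space of smooth elements of $\X_{\ol\Om}$, such that
\[
\|h_t\|_{L^\infty}\le\eps,\qquad\|DW_t\|_{L^\infty}\le C_0,\qquad\|\Phi(u+W_t)-\Phi(u)+F+t\|_\Y\le\eps.
\]
The constant $C_0$ depends only on $M$ and $\|F\|_{L^\infty}$. If $F+t$ has only a $0$-component, then $w_t=0$. If $u=u_e$, we can also arrange that
\begin{equation}\label{eq:flatwave}
\|\Phi(u_e+\sigma W_t)+\sigma^2(F+t)\|_\Y\le\eps\sigma^2\qquad\text{for }0\le\sigma\le1.
\end{equation}
\end{lemma}

\begin{proof}
{\bf Step 1: Plane waves.} Fix a constant metric $g_0$ and a vector $(\varrho,n\xi)\in\CC$, with $|\xi|=1$ and $|n|\le\varrho$. Put
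\[
a=\tfrac12\big(\sqrt{\varrho+n}+\sqrt{\varrho-n}\big),\qquad b=\tfrac12\big(\sqrt{\varrho+n}-\sqrt{\varrho-n}\big),
\]
so that $a^2+b^2=\varrho$ and $2ab=n$. Complete $\xi$ to an orthonormal basis $\xi_1,\xi_2,\xi_3=\xi$, and put $z_i=\xi_i\cdot\theta_0x$. Let
\[
\varphi=\sqrt2\,a\lambda^{-1}\sin(\lambda z_3),\qquad\beta=\sqrt2\,b\cos(\lambda z_3),
\]
and let $u_\lambda$ be the maximal data
\[
g_\lambda=e^{2\varphi}dz_1^2+e^{-2\varphi}dz_2^2+dz_3^2,\qquad k_\lambda=\beta\big(e^{2\varphi}dz_1^2-e^{-2\varphi}dz_2^2\big).
\]
The planes $\{z_3=\text{const}\}$ are flat and have principal curvatures $\pm\varphi'$. Therefore $R(g_\lambda)=-2\varphi'^2$, and
\[
\mu=-(\varphi'^2+\beta^2),\qquad J=-2\beta\varphi'\,dz_3.
\]
It follows that $\Phi(u_\lambda)\to-(\varrho,n\xi)$ in distributions as $\lambda\to\infty$. On the other hand,
\[
g_\lambda=g_0+O(\lambda^{-1}),\qquad Du_\lambda=\sqrt2\cos(\lambda z_3)Z+O(\lambda^{-1}),
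\]
where $Z$ is constant and linear in $(a,b)$. Passing to the limit in \eqref{eq:Phi} gives
\begin{equation}\label{eq:QZ}
Q(g_0)(Z,Z)=-(\varrho,n\xi).
\end{equation}

{\bf Step 2: Localisation.} For $\zeta\in\R^3\setminus\{0\}$, let $\pi=e-\zeta\otimes\zeta/|\zeta|^2$. The map $\sigma\mapsto|\zeta|^4\big(\pi\sigma\pi-\frac12\tr(\pi\sigma)\pi\big)$ on symmetric matrices is polynomial in $\zeta$. It is the symbol of a fourth-order operator $\mathbb T$ in the variables $y=\theta_0x$, whose values are trace-free and divergence-free. Let $E=\xi_1\otimes\xi_1-\xi_2\otimes\xi_2$. For $\chi\in C_c^\infty$, define $W=(h,w,0)$ by
\[
h=\lambda^{-4}\theta_0\,\mathbb T(2\chi\varphi E)\,\theta_0,\qquad w=\lambda^{-4}\mathbb T(\chi\beta E).
\]
The symbol at $\zeta=\pm\xi$ fixes $E$. Together with \eqref{eq:L}, this gives
\begin{equation}\label{eq:W}
L_{g_0}W=0,\qquad h=O(\lambda^{-1}),\qquad DW=\sqrt2\,\chi\cos(\lambda z_3)Z+O(\lambda^{-1}).
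\end{equation}

{\bf Step 3: Decomposition of the matter.} Let $e_1,e_2,e_3$ be the standard basis of $\R^3$. Write $F+t=\sum_{i=0}^3F_t^{(i)}$, where
\[
F_t^{(0)}=F-(6c\mathbf 1_V,0),\qquad F_t^{(i)}=\big(2c\mathbf 1_V+\tfrac13t^0,\ t^ie_i\big)\quad(i=1,2,3).
\]
Each summand takes values in $\CC$. Consider the cubes $q\subset\Om$ of a grid of mesh $\ell$. The mean of $F_t^{(i)}$ over $q$ is a vector $(\varrho,n\xi)\in\CC$, where $\xi$ can be chosen independent of $t$, and $\varrho,n$ are affine in $t$.

Divide $q$ into four congruent slabs. In the $i$-th slab choose $\chi_{q,i}\in C_c^\infty$ with $0\le\chi_{q,i}\le3$ and $\int\chi_{q,i}^2=|q|$. Let $G_t$ be the sum over $(q,i)$ of $\chi_{q,i}^2(\varrho,n\xi)$. It is uniformly bounded and has the same mean as $F+t$ on each cube. By Poincar\'e's inequality,
\begin{equation}\label{eq:G}
\|G_t-F-t\|_\Y\lesssim\ell+\big|\Om\setminus\textstyle\bigcup q\big|^{1/p}.
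\end{equation}
Let $g_q$ be the value of $g$ at the centre of $q$. Let $W_t$ be the sum over $(q,i)$ of the waves of Step 2, with $g_0=g_q$ and $\chi=\chi_{q,i}$. It is linear in the coefficients $a,b$, which are continuous in $t$, and $b=0$ when $n=0$. The supports are disjoint, so the first two bounds of the lemma hold for large $\lambda$.

{\bf Step 4: The error.} Write $W=W_t$, $h=h_t$, and let $\hat g$ equal $g_q$ on $q$. By \eqref{eq:W}, $\pr_i(A^i(\hat g)DW)=0$. Hence
\begin{align*}
\Phi(u+W)-\Phi(u)={}&\pr_i\big((A^i(g+h)-A^i(g))D(u+W)\big)\\
&+(Q(g+h)-Q(g))\big(D(u+W),D(u+W)\big)\\
&+\pr_i\big((A^i(g)-A^i(\hat g))DW\big)+(Q(g)-Q(\hat g))(DW,DW)\\
&+2Q(g)(Du,DW)+Q(\hat g)(DW,DW).
\end{align*}
In $\Y$, the first two lines are $O(\lambda^{-1})$ for fixed $\ell$. The third line is $O(\ell^\alpha)$ uniformly for large $\lambda$, because $g\in C^\alpha$. By \eqref{eq:QZ}, \eqref{eq:W} and the Riemann--Lebesgue lemma, the last line converges to $-G_t$ weakly in $L^{p/2}$, hence strongly in $\Y$. The convergence is uniform in $t$, since this line is a quadratic polynomial in finitely many bounded coefficients $a,b$. In view of \eqref{eq:G}, it suffices to choose first $\ell$ small and then $\lambda$ large.

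If $u=u_e$ and $W$ is replaced by $\sigma W$, then the first two lines are $O(\sigma^2\lambda^{-1})$, the third vanishes, and the last is $\sigma^2Q(e)(DW,DW)$. This proves \eqref{eq:flatwave}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:subtract}}
Put $G=\Phi(u)-F$.

\medskip
{\bf Step 1: Regularisation.} Let $u_*$ be a triple of class $H^s$ that agrees with $u$ outside $\ol\Om$. Then $u-u_*$ is supported in $\ol\Om$, so it is a limit in $\X$ of triples in $C_c^\infty(\Om)$. This gives data $u_n\to u$ of class $H^s$ that equal $u$ outside $\ol\Om$. They can be chosen maximal or time-symmetric if $u$ is.

By assumption, $F=F'+(7c\chi,0)$, where $F'$ is dominant, $c>0$, and $0\le\chi\in C_c^\infty(\Om)$ equals $1$ on a ball $V$. Decompose $F'$ by a partition of unity, translate the pieces into $\Om$, and mollify. These operations preserve dominance. We obtain $F_n\in C_c^\infty(\Om;\CC)$ with $F_n\to F$ in $\Y$ and $F_n-(7c,0)\in\CC$ on $V$.

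The source $G+F_n-\Phi(u_n)$ is supported in $\ol\Om$, lies in $H^{s-2}$, and tends to $0$ in $\Y$. Apply Proposition \ref{prop:corr} to $u_n$ with this source and $n$ large. We get data $\tilde u$ of class $H^s$, arbitrarily close to $u$ in $\X$ and equal to $u$ outside $\ol\Om$, such that
\[
\Phi(\tilde u)=G+\tilde F,\qquad\tilde F=F_n+\psi_n\in C_c^\infty(\Om;\CC),\qquad\tilde F-(6c,0)\in\CC\ \text{ on }V.
\]

{\bf Step 2: The fixed point.} Let $C_0$ be the constant of Lemma \ref{lem:waves} for $\tilde u$ and $\tilde F$. Choose $M$ such that $\tilde u+W\in\U_M$ whenever $W=(h,w,0)\in\X_{\ol\Om}$, $\|DW\|_{L^\infty}\le C_0$, and $\|h\|_{L^\infty}$ is small enough. This choice does not involve $\E$. Now let $\delta,C,\E$ be given by Proposition \ref{prop:corr} for $\Om,V,M$.

Let $W_t$, $t\in\T$, be given by Lemma \ref{lem:waves} with a small tolerance $\eps'\le\min(\delta,c/C)$. The source
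\[
G-t-\Phi(\tilde u+W_t)
\]
is supported in $\ol\Om$, lies in $H^{s-2}$, is continuous in $t$, and has norm at most $\eps'$ in $\Y$. Proposition \ref{prop:corr} gives $v_t$ and $\psi(t)\in\E$, continuous in $t$, with
\[
\Phi(\tilde u+W_t+v_t)=G-t+\psi(t),\qquad\|v_t\|_\X+\|\psi(t)\|_{L^\infty}\le C\eps'\le c.
\]
So $\psi$ maps the compact convex set $\T$ into itself, and by Brouwer's theorem it has a fixed point $t$. For this $t$, the data $u'=\tilde u+W_t+v_t$ satisfy $\Phi(u')=G$. They are of class $H^s$ by part (2) of Proposition \ref{prop:corr}. The metric $g'$ is uniformly close to $g$ if $n$ is large and $\eps'$ is small.

No correction changes $\tau$. In the time-symmetric case, we replace $\E$ by its subspace of elements $(\psi^0,0)$ and use part (3) of Proposition \ref{prop:corr}. \qed

\section{Proof of the main Theorem \ref{thm:main}}\label{sec:main}

Clearly (b) implies (a). Conversely, let $u$ be an extension as in (a). Fix a small $m>0$ and a cut-off $0\le\chi\le1$ that equals $1$ on $B_{1/2}$ and is supported in $B_1$. For large $R$, put
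\[
\tilde u=\chi u^R+(1-\chi)u^{(m)},\qquad F_R=\chi\Phi(u^R)+\Phi(u^{(m)})-\Phi(\tilde u).
\]
Since $u^{(m)}=u_e$ on $B_{9/8}$, the distribution $F_R$ is supported in $\{\frac12\le r\le1\}$. By asymptotic flatness, $F_R\to0$ in $\Y$, and $\tilde u$ converges to $u^{(m)}$ in a neighbourhood of $\{\frac14\le r\le2\}$.

Apply Proposition \ref{prop:corr} on $B_2\setminus\ol{B_{1/4}}$ with $V=V_*$. For large $R$, we obtain data $\hat u$ with
\[
\Phi(\hat u)=\chi\Phi(u^R)+\Phi(u^{(m)})+\psi,
\]
where $\psi$ is supported in $V_*$ and $\|\psi\|_{L^\infty}\to0$ as $R\to\infty$. By \eqref{eq:shell}, for large $R$ the right-hand side is dominant, and strictly dominant on $V_*$.

On $B_{1/R}$, the data $\hat u$ are the rescaled vacuum data $(\bar g,\bar k)$. Outside $B_2$ they are Schwarzschild. So Theorem \ref{thm:subtract} applies with $\Om=B_2\setminus\ol{B_{1/R}}$ and $F=\Phi(\hat u)$. Scaling back gives (b). Every step preserves maximality and time symmetry. \qed

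\section{Large data: proof of Theorem \ref{thm:large}}\label{sec:large}

By Theorem \ref{thm:main}, it suffices to construct an extension with corners that satisfies the dominant energy condition. Write $\Sigma=\pr B_1$. In both constructions below, the glued manifold has one end, on which the rescaled data converge to a constant metric and $k=0$. By uniqueness of collars, it can be identified with $\R^3$ by a diffeomorphism that is the identity on $\ol{B_1}$. After composing with a compactly supported diffeomorphism in the old coordinates and a dilation near infinity, we may assume that the limiting metric is $e$.

\subsection{The maximal case}
We use doubling, as is classical for mean-convex boundaries \cite{GL}. Let $\Gamma\ge0$ be the Dirichlet Green's function of $-\triangle_{\bar g}$ on $B_1$ with pole at $0$. Put $G=1+\eps\Gamma$. On a second copy of $\ol{B_1}\setminus\{0\}$, consider
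\[
g_+=G^4\bar g,\qquad k_+=-G^{-2}\bar k.
\]
The tensor $k_+$ is trace-free and divergence-free for $g_+$. Since $G$ is harmonic and $G\ge1$,
\[
R(g_+)=G^{-4}|\bar k|_{\bar g}^2\ge G^{-12}|\bar k|^2_{\bar g}=|k_+|_{g_+}^2.
\]
So the dominant energy condition holds. Choose coordinates near $0$ with $\bar g(0)=e$. Then $\rho\Gamma(\rho x)\to(4\pi|x|)^{-1}$ in $C^1_{loc}(\R^3\setminus\{0\})$ as $\rho\to0$. Hence inversion turns the puncture into an asymptotically flat end.

Glue this copy to $(\ol{B_1},\bar g,\bar k)$ by the identity of $\Sigma$. The normal $\nu$ points into the second copy, so
\[
H_+=-H+O(\eps),\qquad P_+=-P,\qquad\omega_+=\omega.
\]
Condition \eqref{eq:jump} becomes $2H+O(\eps)\ge2|P|$, which holds for small $\eps$. The extension is maximal, and part (1) follows. \qed

\subsection{The case of one positive expansion}
Replacing $\bar k$ by $-\bar k$ if necessary, assume that $H+P>0$. Let $\gamma$ be the induced metric on $\Sigma$, with Gauss curvature $K_\gamma$.

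\emph{The exterior.} Choose a metric $g_0$ on $\R^3\setminus B_1$ that is a product $dt^2+\gamma$ near $\Sigma$ and equals $e$ outside $B_2$. Fix $\Lambda>0$ with $K_\gamma+\Lambda^2\ge0$ and $R(g_0)+6\Lambda^2\ge0$. Put
\[
k_0=\Lambda g_0\quad(r\le2),\qquad k_0=\Lambda(2/r)^{3/2}\big(e-\tfrac32dr^2\big)\quad(r>2).
\]
For $r<2$ we have $J=0$ and $\mu=\frac12R(g_0)+3\Lambda^2\ge0$. For $r>2$ the data are vacuum; they are a Painlev\'e--Gullstrand slice of the Schwarzschild spacetime. The quantities $H,P,\omega$ do not jump at $r=2$. So $(g_0,k_0)$ is asymptotically flat and satisfies the dominant energy condition.

\emph{The collar.} On $[0,T]\times\Sigma$, consider
\[
g=dt^2+f(t)^2\gamma,\qquad k=\beta'(t)\,dt^2+\Lambda f\cosh\beta\,\gamma,\qquad f'=\Lambda\sinh\beta,\quad f(0)=1.
\]
A direct computation gives
\[
J=0,\qquad\mu=\frac{K_\gamma+\Lambda^2}{f^2}\ge0,
\]
and the slices $\{t=\text{const}\}$ have $\omega=0$ and null expansions $\pm2\Lambda e^{\pm\beta}/f$. Let $\beta$ increase from $-\beta_0$ to $0$, and take $T=T(\beta_0)$ so small that $f\ge\frac12$. At $t=T$, the induced metric and $H,P,\omega$ agree with those of the rescaled exterior $(f(T)^2g_0,f(T)k_0)$, which we attach there.

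At $t=0$ we attach the collar to the ball. Across this corner, the null expansions drop by
\[
a_+=H+P-2\Lambda e^{-\beta_0},\qquad a_-=H-P+2\Lambda e^{\beta_0}.
\]
Condition \eqref{eq:jump} is equivalent to $a_\pm\ge0$ and $a_+a_-\ge|\omega|^2$, with $\omega$ computed from $\bar k$. It holds for large $\beta_0$, which proves part (2). \qed

\section{Small data: proof of Theorem \ref{thm:small}}\label{sec:small}

Let $\Om=B_2\setminus\ol{B_1}$. Take $\E\subset C_c^\infty(V_*;\R^4)$ from Proposition \ref{prop:corr} with $M=2$. Extend $\bar u-u_e$ by Stein's operator and a cut-off to a triple $v_{\rm ext}$ supported in $B_{9/8}$, with vanishing third entry. Then $\Phi(u_e+v_{\rm ext})\in\Y_{\ol\Om}$.

\subsection{Scale-invariant smallness}
For $v=(h,w,0)$ and $f\in\Y_{\ol\Om}$, put
\[
|v|_0=\|h\|_{L^\infty}+\|Dv\|_{L^3},\qquad|f|_0=\|f\|_{W^{-1,3}}.
\]
We use the following theorem of Bourgain--Brezis \cite{BB}. On a bounded connected Lipschitz domain in $\R^3$, every $f\in L^3$ with mean zero is the divergence of some $\zeta\in L^\infty\cap W_0^{1,3}$ with $\|\zeta\|_{L^\infty}+\|\pr\zeta\|_{L^3}\lesssim\|f\|_{L^3}$.

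\begin{lemma}\label{lem:BB}
For every $f\in\Y_{\ol\Om}$ there are $v\in\X_{\ol\Om}$ and $\psi\in\E$ such that
\[
Lv=f+\psi,\qquad|v|_0+\|\psi\|_{L^\infty}\lesssim|f|_0,\qquad\|v\|_\X\lesssim\|f\|_\Y.
\]
\end{lemma}

\begin{proof}
Run the construction of Section \ref{sec:chain} with Lemma \ref{lem:S} in place of Lemma \ref{lem:cell}. Each step is linear and bounded for both exponents $3$ and $p$. This gives everything except the bound on $\|h\|_{L^\infty}$.

By \eqref{eq:L}, $Lv$ is unchanged if we replace the rows of $h-(\tr h)e$ by vector fields with the same divergence and then symmetrise. So let $\zeta\in W^{1,p}$ be a nonzero vector field supported in $\ol\Om$. It suffices to find $\zeta'$, supported in $\ol\Om$ and with the same divergence, such that
\[
\|\zeta'\|_{L^\infty}+\|\pr\zeta'\|_{L^3}\lesssim\|\pr\zeta\|_{L^3},\qquad\|\pr\zeta'\|_{L^p}\lesssim\|\pr\zeta\|_{L^p}.
\]
By a partition of unity, we may assume that $\zeta$ is supported in the closure of a Lipschitz domain $\Om'\subset\Om$, and that there is a closed ball $B$ with $\ol{\Om'}+\delta B\subset\Om$ for $0<\delta\le1$. Let $\zeta_1$ be the Bourgain--Brezis solution of $\Div\zeta_1=\Div\zeta$ on $\Om'$. Let $I_\delta$ be convolution with a mollifier supported in $\delta B$, and put
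\[
\zeta'=\zeta-I_\delta\zeta+I_\delta\zeta_1.
\]
Then $\Div\zeta'=\Div\zeta$. By the inequalities of Morrey and Young,
\[
\|\zeta-I_\delta\zeta\|_{L^\infty}\lesssim\delta^\alpha\|\pr\zeta\|_{L^p},\qquad\|\pr I_\delta\zeta_1\|_{L^p}\lesssim\delta^{-\alpha}\|\pr\zeta\|_{L^3}.
\]
The choice $\delta^\alpha=\|\pr\zeta\|_{L^3}/(C\|\pr\zeta\|_{L^p})\le1$ gives both estimates.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:small}, part (1)]
Let $\RR=\RR_e$. We have the embeddings $L^{3/2}\subset W^{-1,3}$ and $L^{3p/(p+3)}\subset W^{-1,p}$. Together with \eqref{eq:Phi} and H\"older's inequality, they show that for small $\sigma=|u-u_e|_0+|v|_0$,
\begin{align*}
|\RR(u+v)-\RR(u)|_0&\lesssim\sigma|v|_0,\\
\|\RR(u+v)-\RR(u)\|_\Y&\lesssim\sigma\|v\|_\X+\|u-u_e\|_\X|v|_0.
\end{align*}
Start from $u_0=u^{(m)}+v_{\rm ext}$ and $f_0=\Phi(u^{(m)})-\Phi(u_0)=-\Phi(u_e+v_{\rm ext})$, so that $|f_0|_0\lesssim\eps_0$. Given $u_n$ and $f_n$, let $(v_n,\psi_n)$ be provided by Lemma \ref{lem:BB} for $f_n$, and put
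\[
u_{n+1}=u_n+v_n,\qquad f_{n+1}=\RR(u_n)-\RR(u_{n+1}).
\]
Then $\Phi(u_n)+f_n=\Phi(u^{(m)})+\sum_{i<n}\psi_i$. If $m$ and $\eps_0$ are small, induction gives $|u_n-u_e|_0\lesssim m+\eps_0$, $|f_n|_0\le2^{-n}|f_0|_0$, and
\[
\|f_{n+1}\|_\Y\le\tfrac12\|f_n\|_\Y+C2^{-n}\eps_0\Big(\|u_0-u_e\|_\X+\sum_{i<n}\|f_i\|_\Y\Big).
\]
Summing over $n$ shows that $\sum\|f_n\|_\Y<\infty$ for small $\eps_0$. So $u_n$ converges in $\X$ to maximal data $\hat u$ with
\[
\Phi(\hat u)=\Phi(u^{(m)})+\psi,\qquad\psi\in\E,\qquad\|\psi\|_{L^\infty}\lesssim\eps_0.
\]
Fix $m$, and take $\eps_0$ small compared with $m$. Then $\Phi(\hat u)$ is dominant, and strictly dominant on $V_*$. Theorem \ref{thm:subtract} with $F=\Phi(\hat u)$ gives the extension.
\end{proof}

\subsection{Estimates}
\begin{proof}[Proof of Theorem \ref{thm:small}, part (2)]
We may assume that $d>0$. The idea of adding waves whose energy dominates $d^2$ is that of \cite{CR,MOT}.

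{\bf Step 1: Reduction to a quadratic error.} By Proposition \ref{prop:corr}, we can modify $v_{\rm ext}$ in $\ol\Om$ to obtain $v_0\in\X_{\ol{B_2}}$ with
\[
\|v_0\|_\X\lesssim d,\qquad\Phi(u_e+v_0)=\psi_0\in\E.
\]
Thus $\|\psi_0-Lv_0\|_\Y\lesssim d^2$. Let $\ZZ\subset\PP$ be the kernel of the adjoint of $(h,w)\mapsto L(h,w,0)$. Then $Lv_0\perp\ZZ$, so the moments of $\psi_0$ against $\ZZ$ are $O(d^2)$. Hence $\psi_0=\psi'+O(d^2)$ with $\psi'\in\E\cap\ZZ^\perp$.

Every $\psi'\in\E\cap\ZZ^\perp$ equals $Lv'$ for a smooth $v'\in\X_{\ol{V_*}}$. Indeed, by linear algebra there is a smooth $v''\in\X_{\ol{V_*}}$ with $\psi'-Lv''\perp\PP$, and Lemma \ref{lem:S}, rescaled to $V_*$, applies to this difference. We choose $v'$ linear in $\psi'$. Then $v_1=v_0-v'$ satisfies
\[
\|v_1\|_\X\lesssim d,\qquad\Phi(u_e+v_1)\in\Y_{\ol\Om},\qquad\|\Phi(u_e+v_1)\|_\Y\lesssim d^2.
\]

{\bf Step 2: Adding the shell and the waves.} Let $W_t$, $t\in\T$, be given by Lemma \ref{lem:waves} for $u=u_e$, $F=F_*$, $V=V_*$ and a tolerance $\eps$. Put $m=\Lambda^2d^2$ with $\Lambda\ge1$, and
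\[
u_t=u^{(m)}+v_1+\sqrt m\,W_t.
\]
For small $v,v'\in\X$, we have $\|\Phi(u_e+v+v')-\Phi(u_e+v)-\Phi(u_e+v')\|_\Y\lesssim\|v\|_\X\|v'\|_\X$. Together with \eqref{eq:shell} and \eqref{eq:flatwave}, this gives
\[
\|\Phi(u_t)+mt\|_\Y\lesssim\eps m+d^2+d\sqrt m+m^{3/2}\lesssim m\big(\eps+\Lambda^{-1}+\Lambda d\big),
\]
with constants independent of $\eps$ and $\Lambda$. The left-hand side is supported in $\ol\Om$. Fix $\eps$ small, then $\Lambda$ large, then $\eps_0$ small. Proposition \ref{prop:corr} gives $v_t$ with
\[
\Phi(u_t+v_t)=-mt+\psi(t),
\]
where $t\mapsto\psi(t)/m$ maps $\T$ continuously into itself. At a fixed point, $u_t+v_t$ is the required vacuum extension.

The waves $W_t$ range over a fixed bounded subset of a finite-dimensional space of smooth triples, and $\sqrt m=\Lambda d$. So the $H^s$ estimate follows from part (2) of Proposition \ref{prop:corr} and Lemma \ref{lem:para}.
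\end{proof}

\section{Data without extension: proof of Theorem \ref{thm:no}}\label{sec:no}

As for the non-existence of fill-ins in \cite{Mi2}, the obstruction comes from the positive mass theorem. We use the following form of it \cite{SY}: for smooth complete $3$-dimensional data with finitely many asymptotically flat ends that satisfy the dominant energy condition, every end has nonnegative energy.

\medskip
{\bf Step 1: An obstruction.} Let $g_1$ be a smooth scalar-flat metric on $B_3$ that equals $(b/r-a)^4e$ for $2\le r<3$, where $a,b>0$ and $b>3a$. We claim that no rescaled copy of $(\ol{B_{5/2}},g_1,0)$ lies in smooth vacuum data on $\R^3$ that are Schwarzschild outside a ball.

Otherwise, replace the data on $B_2$ by $((b/r-a)^4e,0)$ on $B_2\setminus\{0\}$. The result is smooth, complete and vacuum. In the coordinates $y=x/|x|^2$, the new end is $(b-a/|y|)^4|dy|^2$, which has negative mass. This is a contradiction.

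\medskip
{\bf Step 2: A half-space containing the obstruction.} Choose a smooth $f>0$ on $(0,\infty)$ with
\begin{itemize}
\item $f(r)=r$ for $r\le1$ and for $r\ge7$;
\item $f(r)=b-ar$ on $[2,3]$, for some $a,b>0$;
\item $f''<0$ on $(1,2)\cup(3,4]\cup[6,7)$.
\end{itemize}
Let $0\le\chi\in C_c^\infty((3,7))$ equal $1$ on $[4,6]$, and put
\[
\varphi=\frac{f(r)}r\exp\big(-C\chi(r)(x_1^2+x_2^2)\big).
\]
On the $x_3$-axis, $\triangle\varphi=(f''-4C\chi f)/r$. For large $C$ this is negative when $3<r<7$. Since $R(\varphi^4e)=-8\varphi^{-5}\triangle\varphi$, the closure $K_-$ of the set where the scalar curvature is negative is a compact subset of $\{3<r<7\}$ that misses the axis.

A flow along the meridians, supported in $\{3<r<7\}$, moves $K_-$ into $\{x_3<-3\}$. Push the metric forward by this diffeomorphism. Its scalar curvature $R$ is then nonnegative near the half-space $\{x_3\ge-3\}$. Choose a cut-off $\zeta\ge0$ that equals $1$ on this half-space and vanishes where $R<0$.

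Apply the time-symmetric case of Theorem \ref{thm:subtract} twice, on $\Om=B_2$ and on $\Om=B_7\setminus\ol{B_3}$, each time with $F=\mathbf 1_\Om(\frac12\zeta R,0)$. Both sources are smooth, dominant, and strictly dominant on some ball. Then translate by $3e_3$. We obtain a smooth metric $g_1$ on $\R^3$ that equals $e$ outside $B_{10}$ and is scalar-flat on $\{x_3\ge0\}$. On the compact set $K=\ol{B_{5/2}(3e_3)}\subset\{x_3>0\}$, it has the form considered in Step 1.

\medskip
{\bf Step 3: Concentration at a boundary point.} Let $0<\delta<1$ and let $N$ be large. Fix a smooth nondecreasing function $\vartheta$ that equals $0$ on $(-\infty,1]$ and $1$ on $[2,\infty)$. The map
\[
\Psi(x)=\delta^{\vartheta(-N^{-1}\log r)}x
\]
is a diffeomorphism of $\R^3$ that preserves $\{x_3\ge0\}$. It is the identity for $r\ge e^{-N}$ and equals $\delta x$ for $r\le e^{-2N}$. Put $\rho=e^{-2N}/10$, and let $g$ be the pull-back under $\Psi$ of the metric with components $g_1(x/(\delta\rho))$. Then $g$ is scalar-flat on $\{x_3\ge0\}$, and
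\[
g-e=(\Psi^*e-e)+\delta^2(g_1-e)(x/\rho).
\]
By scaling, the second term is $O(\delta^2)$ in $H^{3/2}(\R^3)$, uniformly in $N$. The first term is supported in $B_1$. Its second derivatives vanish outside $\{e^{-2N}\le r\le e^{-N}\}$ and are bounded there by $C_\delta N^{-1}r^{-2}$. Since $W^{2,3/2}(\R^3)\subset H^{3/2}(\R^3)$,
\[
\|\Psi^*e-e\|_{H^{3/2}}\lesssim\|\pr^2(\Psi^*e)\|_{L^{3/2}}\le C_\delta N^{-1/3}.
\]
Choosing first $\delta$ small and then $N$ large gives $\|g-e\|_{H^{3/2}}<\eps$.

Let $\bar g$ be the restriction of $g$ to the closed unit ball centred at $e_3$. For large $N$, this ball contains $\rho K$ in its interior, and there $g$ is a rescaled copy of $(K,g_1)$. If $(\bar g,0)$ had an asymptotically flat extension satisfying the dominant energy condition, then Theorem \ref{thm:main} with $s=\infty$ would contradict Step 1. \qed

\appendix
\section{Higher regularity}\label{app}

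Let $T_a$ denote Bony's paraproduct and $\langle\pr\rangle=(1-\triangle)^{1/2}$. For $\sigma\ge1$ and $\varsigma\in\R$, we use the estimates
\begin{align}
\|T_ab\|_{H^\varsigma}&\lesssim\|a\|_{L^\infty}\|b\|_{H^\varsigma},\label{A1}\\
\|ab-T_ab\|_{H^{\sigma-1+\alpha}}&\lesssim\|a\|_{H^\sigma}\|b\|_{L^p},\label{A2}\\
\|bc\|_{H^{\sigma-2+\alpha}}&\lesssim\|b\|_{H^{\sigma-1}}\|c\|_{L^p}+\|b\|_{L^p}\|c\|_{H^{\sigma-1}},\label{A3}\\
\big\|[T_a,\langle\pr\rangle^{\varsigma'}]b\big\|_{H^{\varsigma-\varsigma'+\alpha}}&\lesssim\|a\|_{C^\alpha}\|b\|_{H^\varsigma}\qquad(\varsigma'\in\R),\label{A4}
\end{align}
see \cite{Bo,BCD,Ta}. Estimate \eqref{A2} follows from the standard paraproduct and remainder bounds, because $L^p\subset B^{-3/p}_{\infty,\infty}$ and $\sigma>3/p$. Estimate \eqref{A3} is the fractional Leibniz rule in $W^{\sigma-1,q}$, with $\frac1q=\frac12+\frac1p$, followed by Sobolev embedding.

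\begin{lemma}\label{lem:para}
Let $u_0=(g_0,0,0)$ be constant, and assume that $\|u-u_0\|_\X\le M$ and $M^{-1}e\le g,g_0\le Me$. Put $a^i=A^i(g)-A^i(g_0)$. Then for $\sigma\ge1$,
\[
\|\RR_{g_0}(u)-\pr_iT_{a^i}Du\|_{H^{\sigma-2+\alpha}}+\|\RR_{g_0}(u)\|_{H^{\sigma-2}}\le C_{\sigma,M}\|u-u_0\|_{\X^\sigma}.
\]
\end{lemma}

\begin{proof}
We have $\RR_{g_0}(u)=\pr_i(a^iDu)+Q(g)(Du,Du)$. By Moser's estimate, $a^i$ and $Q(g)-Q(g_0)$ are bounded in $H^\sigma$ by $C\|g-g_0\|_{H^\sigma}$. The first term is therefore handled by \eqref{A1} and \eqref{A2}. The same two estimates bound $Q(g)(Du,\cdot)$ in $H^{\sigma-1}$ by $C\|u-u_0\|_{\X^\sigma}$. This factor is also bounded in $L^p$, so \eqref{A3} applies to the second term.
\end{proof}

\begin{proof}[Proof of \eqref{eq:cellreg}]
We use the notation from the proof of Lemma \ref{lem:cell}, including the cut-off. It suffices to bound $\|f\|_{H^{s-2}}$ by a constant times $I=\|F\|_{\Y^s}+\|u-u_0\|_{\X^s}$. For $s=1$ this is known, since $f\in\Y$ has compact support.

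Put $a^i=A^i(g+h)-A^i(g_0)$ and $\mathcal M=\pr_iT_{a^i}DS$. The operator $DS$ has order $-1$, and $\|a^i\|_{C^\alpha}\lesssim\delta_0$. By \eqref{A1}, $1+\mathcal M$ is invertible on both $L^2$ and $H^{-1}$ if $\delta_0$ is small. This smallness condition does not depend on $s$. Equation \eqref{eq:fix} reads
\[
(1+\mathcal M)f=G:=F+\RR(u)-\pr_iT_{a^i}Du-\big(\RR(u+v)-\pr_iT_{a^i}D(u+v)\big).
\]
Suppose that $\|f\|_{H^{\sigma-2}}\lesssim I$ for some $\sigma\in[1,s)$, so that $\|v\|_{\X^\sigma}\lesssim I$. Let $\varsigma=\min(\sigma+\alpha,s)-2$. By Lemma \ref{lem:para} and \eqref{A1}, $\|G\|_{H^\varsigma}\lesssim I$. By \eqref{A4} and the pseudodifferential calculus, $[\mathcal M,\langle\pr\rangle^\varsigma]$ has order $\varsigma-\alpha\le\sigma-2$. Hence
\[
(1+\mathcal M)\langle\pr\rangle^\varsigma f=\langle\pr\rangle^\varsigma G+[\mathcal M,\langle\pr\rangle^\varsigma]f
\]
is bounded in $L^2$ by a constant times $I$. Since $\langle\pr\rangle^\varsigma f\in H^{-1}$, the invertibility of $1+\mathcal M$ on both spaces gives $\|f\|_{H^\varsigma}\lesssim I$. After finitely many such steps we reach $\varsigma=s-2$.
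\end{proof}

\end{document}
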